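\documentclass[11pt,a4paper]{amsart}
\usepackage[textwidth=158mm,textheight=243mm,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\one}{\mathbf1}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\title[Independent rounding and dimension-free concentration]
{Optimal comparison with independent rounding and dimension-free concentration for all matroids}
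\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that every point $p$ of every matroid base polytope has a
rounding that is dominated in convex order by independent rounding,
dilated by the optimal factor two. The random basis $X$ has mean $p$,
and it can be coupled with independent Bernoulli variables $Y$ so that
$\E[Y\mid X]=(X+p)/2$. Moment bounds for independent sums therefore pass
to basis sums in every normed space. Under the same law, convex Lipschitz
functions have subgaussian upper tails with no dependence on the rank or
the size of the matroid, and submodular functions have at least their
independent expectation.

A second law with the same marginals satisfies Talagrand's convex distance
inequality with an absolute constant, and the matrix bounded-differences
inequality with noncommutative variance. This family of laws contains the
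random minimum spanning tree of every graph.

Both constructions apply to all $0/1$ polytopes. The best constant in the
convex-order comparison is exactly the largest Hamming length of an edge.
A family of $0/1$ polytopes admits dimension-free concentration for all
prescribed marginals if and only if these lengths are bounded.
\end{abstract}
\maketitle

\section{Introduction}

A matroid constraint costs at most a factor two over independent rounding.
This holds for every matroid, every vector of marginals, and every convex
functional of the rounding error. The number two is the Hamming length of
a basis exchange. For a general $0/1$ polytope, the cost is the length of
its longest edge.

Ercan \cite{Ercan} proved that an exchange-Lipschitz observable of a
product-field basis of rank $r$ is subgaussian at scale $\sqrt r$, and
that basis sums obey matrix Chernoff bounds. Independent variables have
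two stronger properties. Their convex Lipschitz functions fluctuate at
scale one \cite{Talagrand}, and their sums are understood in norms for
which trace exponentials lose a logarithm or are unavailable. We obtain
both properties for all matroids by choosing the law differently: the
random basis maximizes a random linear objective.

Section~\ref{sec:walls} contains the geometry shared by all the proofs.
Sections~\ref{sec:order}--\ref{sec:exponential} treat the first law and
Section~\ref{sec:logistic} treats the second; these two parts are
independent. Section~\ref{sec:sharp} gives the lower bounds.

\subsection{Comparison with independent coordinates}
Let $P\subseteq\R^n$ be a polytope with vertex set
$\Omega\subseteq\{0,1\}^n$. Put $D(x,y)=\{j:x_j\ne y_j\}$, and let
$\kappa(P)$ be the largest value of $|D(x,y)|$ over the edges $\{x,y\}$
of $P$. Throughout, $k\ge\max\{1,\kappa(P)\}$. The edges of a matroid base
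polytope are single exchanges \cite{GGMS}, so $k=2$ is allowed for every
matroid. A \emph{rounding} of $p\in P$ is a random vertex with mean $p$.

Let $V$ be the span of the differences of vertices, and put
$h(\theta)=\max_{x\in\Omega}\ip\theta x$. For $p$ in the relative
interior of $P$, draw $\theta\in V$ with density proportional to
\begin{equation}\label{eq:density}
 e^{-\varphi(\theta)},\qquad \varphi(\theta)=h(\theta)-\ip\theta p,
\end{equation}
and let $X$ be the vertex maximizing $\ip\theta\cdot$. We call the law of
$X$ the \emph{Wachspress law} at $p$. For a boundary point, the
construction is applied to the smallest face containing it.

\begin{theorem}[Convex-order comparison]\label{thm:order}
Let $X$ have the Wachspress law at $p\in P$. Then $\E X=p$, and $X$ can
be coupled with a vector $Y$ of independent variables
$Y_j\sim\operatorname{Bernoulli}(p_j)$ so that
\begin{equation}\label{eq:regression}
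 \E[Y-p\mid X]=\frac{X-p}{k}.
\end{equation}
Consequently, for every convex $\Phi:\R^n\to\R$,
\begin{equation}\label{eq:order}
 \E\,\Phi(X-p)\le\E\,\Phi\bigl(k(Y-p)\bigr).
\end{equation}
\end{theorem}

For a matroid, vectors $A_j$ in any normed space, and $q\ge1$, this gives
\begin{equation}\label{eq:norms}
 \Bigl(\E\Bigl\|\sum_j(X_j-p_j)A_j\Bigr\|^q\Bigr)^{1/q}
 \le2\Bigl(\E\Bigl\|\sum_j(Y_j-p_j)A_j\Bigr\|^q\Bigr)^{1/q}.
\end{equation}
The law depends on neither the vectors nor the norm. In particular,
the sharp norm estimates for independent random matrices in
\cite{BvH,BrvH} transfer to all matroids. As an illustration, put any
matroid on the edges of a $d$-vertex simple graph, and suppose that $p$
has fractional degrees at most $\Delta$. By \eqref{eq:norms} and
\cite{BvH}, the centered adjacency matrix of $X$ has expected norm
$O(\sqrt\Delta+\sqrt{\log d})$. The matrix Bernstein inequality gives
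$O(\sqrt{\Delta\log d}+\log d)$.

The model for \eqref{eq:order} is Hoeffding's comparison of sampling
without and with replacement \cite{Hoeffding}. On matroids, swap and
pipage rounding preserve marginals and satisfy scalar Chernoff bounds
\cite{CVZ} and matrix Chernoff bounds \cite{HarveyOlver}. Convex-order
comparisons with a Gaussian reference, including roundings on base
polyhedra, are studied in \cite{ErcanBalancing}. The reference in
Theorem~\ref{thm:order} is independent rounding of $p$ itself, so it
retains the variances and the boundedness of the coordinates.

The probabilities $\Pr(X=x)$ are the barycentric coordinates of Wachspress
and Warren, in their polar-volume form \cite{Wachspress,Warren,JSWD}.
For matroids, the integral of \eqref{eq:density} is, up to normalization,
Panzer's Hepp bound \cite{Panzer}. We are not aware of an earlier use of
these coordinates for concentration.

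\subsection{A sharp exponential inequality}
A \emph{certificate} for $F:\Omega\to\R$ is a map
$\alpha:\Omega\to[0,\infty)^n$ such that
\begin{equation}\label{eq:certificate}
 F(x)-F(y)\le\sum_{j\in D(x,y)}\alpha_j(x)\qquad(x,y\in\Omega).
\end{equation}
If $F$ is convex and $L$-Lipschitz on $\R^n$, the absolute values of the
entries of a subgradient form a certificate with $|\alpha(x)|\le L$.
Here $|\cdot|$ denotes the Euclidean norm.

\begin{theorem}[Rank-free nonlinear concentration]\label{thm:exponential}
Let $X$ have the Wachspress law at $p$, and let $\alpha$ be a certificate
for $F$. Put $W(x)=\sum_j|x_j-p_j|\,\alpha_j(x)^2$. Then
\begin{equation}\label{eq:exponential}
 \E\exp\Bigl(F(X)-\frac k2W(X)\Bigr)\le\exp\bigl(\E F(X)\bigr),
 \qquad \Var F(X)\le k\,\E W(X).
\end{equation}
In particular, every convex $1$-Lipschitz function satisfies
\begin{equation}\label{eq:upper}
 \Pr\{F(X)\ge\E F(X)+t\}\le e^{-t^2/(2k)}\qquad(t\ge0).
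\end{equation}
\end{theorem}

For a matroid, the right side of \eqref{eq:upper} is $e^{-t^2/4}$.
For the same functions of a product-field basis, the exchange bound of
\cite{Ercan} gives $e^{-t^2/(4r)}$. Earlier Lipschitz estimates at scale
$\sqrt r$ appear in \cite{PemantlePeres,CGM}.

The proof uses concavity of the moment-measure functional of
Cordero-Erausquin--Klartag \cite{CEK}. The passage from such concavity
to an infimum-convolution inequality follows Maurey \cite{Maurey} and
Bobkov--Ledoux \cite{BobkovLedoux}. The additional ingredient is that the
loss in objective value dominates a sum of exponentially distributed
margins, one for each changed coordinate.

\subsection{The convex distance and matrix observables}
Let $\xi_1,\ldots,\xi_n$ be independent with distribution function
$(1+e^{-t})^{-1}$. For $a\in\R^n$, the \emph{logistic law} with shift $a$
is the law of the vertex maximizing $\ip{a+\xi}\cdot$.

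\begin{theorem}[Convex distance and matrix concentration]\label{thm:logistic}
Every $p\in P$ is the mean of a logistic law on the smallest face
containing $p$. Every logistic law $\mu$ on $P$, or on a face of $P$,
has the following properties.
\begin{enumerate}
\item For every nonempty $S\subseteq\Omega$,
\begin{equation}\label{eq:talagrand}
 \mu(S)\,\E_\mu\exp\Bigl(\frac{\dist(X,\conv S)^2}{20k^2}\Bigr)\le1.
\end{equation}
\item Let $A$ be a Hermitian $d\times d$ matrix function on $\Omega$.
Suppose that $C_1,\ldots,C_n\succeq0$ satisfy
\begin{equation}\label{eq:differences}
 (A(x)-A(y))^2\preceq|D(x,y)|\sum_{j\in D(x,y)}C_j
\end{equation}
on every edge. Then, for every Hermitian $K$ and real $t$,
\begin{equation}\label{eq:laplace}
 \E_\mu\Tr e^{K+t(A-\E_\mu A)}
 \le\Tr\exp\Bigl(K+\frac{k^2t^2}{2}\sum_jC_j\Bigr).
\end{equation}
\end{enumerate}
\end{theorem}

On the cube, $\dist(x,\conv S)$ is Talagrand's convex distance. Thus, on
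every matroid, a convex $1$-Lipschitz function deviates from its median by
$t$ or more with probability at most $4e^{-t^2/80}$.
Hypothesis \eqref{eq:differences} holds whenever $A$ is defined on the cube
and flipping coordinate $j$ changes it by a matrix whose square is at most
$C_j$. For $k=2$, the Laplace method then gives
\[
 \Pr\{\lambda_{\max}(A-\E A)\ge u\}
 \le d\exp\Bigl(-\frac{u^2}{8\|\sum_jC_j\|}\Bigr).
\]
This has the form of Tropp's bounded-differences inequality for independent
variables \cite{Tropp}.

At shift zero, the logistic law of a matroid is the output of the greedy
algorithm run in a uniformly random order. Theorem~\ref{thm:logistic}
therefore applies to the minimum spanning tree of every connected graph
with independent, identically distributed continuous weights.

Adamczak--Polaczyk \cite{AP} proved the convex distance inequality for
Bernoulli variables conditioned on their sum, that is, for uniform
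matroids with a product field. They isolated a sufficient condition: a
modified logarithmic Sobolev inequality for a chain in which each
coordinate flips at bounded rate from every state. We follow this strategy,
with the self-bounding argument of Boucheron--Lugosi--Massart \cite{BLM}.
The new step is the construction of such a chain on every matroid.
Maximizers of independently perturbed objectives are studied in
\cite{Rosen,PapandreouYuille,Berthet}.

\subsection{Edge length is the exact obstruction}

\begin{theorem}[Sharpness on every polytope]\label{thm:sharp}
Let $P$ have at least two vertices, and let $c>0$.
\begin{enumerate}
\item If every $p\in P$ has a rounding satisfying \eqref{eq:order} with
$c$ in place of $k$, then $c\ge\kappa(P)$.
\item The same conclusion holds for either inequality in
\eqref{eq:exponential}.
\item If every $p\in P$ has a rounding satisfying \eqref{eq:talagrand}
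with $c$ in place of $20k^2$, then $c\ge\kappa(P)/\log3$.
\end{enumerate}
\end{theorem}

The constants in Theorem~\ref{thm:order} and \eqref{eq:exponential} are
thus optimal for each polytope separately. A family of polytopes has roundings
satisfying the convex distance inequality with a common constant exactly
when $\kappa$ is bounded on the family.

The two laws generally differ from each other and from the product-field
law. We do not prove the convex distance inequality for all product-field
laws or for all strongly Rayleigh measures. We also leave open a subgaussian
lower tail for convex functions under the Wachspress law, and whether $k^2$
can be replaced by $k$ in \eqref{eq:talagrand}. If the automorphism group of
a matroid is transitive on bases, the Wachspress law at the barycenter and
the logistic law at shift zero are both uniform. In that case
Theorems~\ref{thm:order}--\ref{thm:logistic} all hold for the uniform law.
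Finite projective geometries are examples.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Random objectives, thresholds, and walls}\label{sec:walls}

When one coordinate of the objective varies, the maximizer moves once,
along an edge. The weight with which an edge is crossed does not depend on
which of its coordinates is varied. This symmetry will bound the rate at
which a coordinate is flipped by all the others together.

Every rounding of $p$ is supported on the smallest face containing $p$, and
the edges of that face are edges of $P$. We replace $P$ by the face and
discard its constant coordinates. The case of a single vertex is trivial.
Thus each coordinate takes both values on $\Omega$, and $p$ lies in the
relative interior. In particular $0<p_j<1$, and for some $\delta>0$,
\begin{equation}\label{eq:coercive}
 h(\theta)-\ip\theta p\ge\delta|\theta|\qquad(\theta\in V).
\end{equation}

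Let $U$ be either $V$ or $\R^n$, and let $\theta\in U$ have a positive
continuous density $\rho$. The maximizer $X$ is almost surely unique;
write $\mu$ for its law. The normal cone
$N(x)=\{\theta\in U:\ip\theta x=h(\theta)\}$ has nonempty interior, so
$\mu(x)>0$ for every vertex.

\subsection{Coordinate lines}
Let $v_j$ be the orthogonal projection of $e_j$ onto $U$. Then
\begin{equation}\label{eq:direction}
 \ip{v_j}{x-y}=x_j-y_j\qquad(x,y\in P).
\end{equation}
Fix a line $\ell\subseteq U$ parallel to $v_j$. By \eqref{eq:direction},
the comparison between two vertices with the same $j$th coordinate is
constant along $\ell$. For almost every $\ell$ and each $b\in\{0,1\}$,
there is therefore a unique best vertex $x^b(\ell)$ among those with $j$th
coordinate $b$. The two vertices $x^0(\ell),x^1(\ell)$ tie at a unique
point $\theta_\ell\in\ell$. They are the only maximizers there, so they
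form an edge.

Write $\ell_j$ for the line through $\theta$ parallel to $v_j$, and define
$s_j$ by $\theta=\theta_{\ell_j}+s_jv_j$. Then
$s_j=\ip\theta{x^1(\ell_j)-x^0(\ell_j)}$. Hence
\begin{equation}\label{eq:threshold}
 X=x^1(\ell_j)\ \text{ if }s_j>0,\qquad
 X=x^0(\ell_j)\ \text{ if }s_j<0,
\end{equation}
and the \emph{margin} $m_j=|s_j|$ satisfies
\begin{equation}\label{eq:margin}
 m_j=\min\{\ip\theta{X-z}:z\in\Omega,\ z_j\ne X_j\}.
\end{equation}
The conditional density of $s_j$ given $\ell_j=\ell$ is
\[
 \rho_\ell(s)=\frac{\rho(\theta_\ell+sv_j)}
                   {\int_\R\rho(\theta_\ell+tv_j)\,dt}.
\]

\subsection{Wall weights}
For an edge $\{x,y\}$, the \emph{wall} $N(x)\cap N(y)$ has codimension one
in $U$. With $d\sigma$ denoting its surface measure, put
\[
 w(x,y)=\frac1{|y-x|}\int_{N(x)\cap N(y)}\rho\,d\sigma>0.
\]
Set $w(x,y)=0$ for all other pairs. The weights are symmetric.

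\begin{lemma}[One weight for all coordinates of an edge]\label{lem:wall}
For every edge $\{x,y\}$ and every $j\in D(x,y)$,
\[
 w(x,y)=\E\bigl[\rho_{\ell_j}(0)\,
   \one\{\{x^0(\ell_j),x^1(\ell_j)\}=\{x,y\}\}\bigr].
\]
\end{lemma}
\begin{proof}
Up to a null set, the lines whose pair is $\{x,y\}$ are parametrized by
their points $\theta_\ell$ on the wall. The unit normal of the wall is
$(y-x)/|y-x|$. By \eqref{eq:direction}, the map
$(\theta_\ell,s)\mapsto\theta_\ell+sv_j$ has Jacobian $1/|y-x|$.
The expectation therefore equals
\[
 \frac1{|y-x|}\int_{N(x)\cap N(y)}\rho_\ell(0)
   \int_\R\rho(\theta_\ell+sv_j)\,ds\,d\sigma(\theta_\ell),
\]
and the integrand is $\rho(\theta_\ell)$.
\end{proof}

For both densities below, $\rho_\ell(0)\le1/4$, so the weights are finite.

\begin{lemma}[Margins add]\label{lem:regret}
For almost every $\theta$ and every $y\in\Omega$,
\[
 h(\theta)-\ip\theta y\ge\frac1k\sum_{j\in D(X,y)}m_j.
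\]
\end{lemma}
\begin{proof}
Write $x=X$. The points of $P$ that agree with $x$ outside $D(x,y)$ form
a face containing $x$ and $y$. Its tangent cone at $x$ is generated by its
edges. Thus
\[
 y-x=\sum_z\lambda_z(z-x),\qquad\lambda_z\ge0,
\]
where $z$ ranges over neighbors of $x$ with $D(x,z)\subseteq D(x,y)$.
A coordinate of $x$ can change in only one direction. Reading coordinate
$j\in D(x,y)$ in this identity therefore gives
$\sum_{z:\,j\in D(x,z)}\lambda_z=1$.
By \eqref{eq:margin}, $\ip\theta{x-z}\ge m_j$ for each of the at most $k$
indices $j\in D(x,z)$. Hence
\[
 \ip\theta{x-y}=\sum_z\lambda_z\ip\theta{x-z}
 \ge\frac1k\sum_z\lambda_z\sum_{j\in D(x,z)}m_j
 =\frac1k\sum_{j\in D(x,y)}m_j.\qedhere
\]
\end{proof}

\section{Wachspress laws and the convex order}\label{sec:order}

Take $U=V$ and $\rho\propto e^{-\varphi}$; this is integrable by
\eqref{eq:coercive}. For this density, resampling along a coordinate line
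makes that coordinate a fresh Bernoulli variable. We collect one such
variable for each coordinate along a single reversible trajectory.

\begin{lemma}[Fresh coordinates]\label{lem:fresh}
For every $j$, the following statements hold.
\begin{enumerate}
\item $X_j$ is $\operatorname{Bernoulli}(p_j)$ and is independent of $\ell_j$.
\item Given $X=x$, the margin $m_j$ is exponential with rate $|x_j-p_j|$.
\item The rates $q(x,y)=w(x,y)/\mu(x)$ satisfy
\begin{equation}\label{eq:balance}
 \sum_{y:\,y_j\ne x_j}q(x,y)=|x_j-p_j|\qquad(x\in\Omega).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:direction} and \eqref{eq:threshold},
$\varphi(\theta_\ell+sv_j)=\varphi(\theta_\ell)+s_+-p_js$. Therefore
\[
 \rho_\ell(s)=p_j(1-p_j)\,e^{-s_++p_js},
\]
which does not depend on $\ell$. The positive half-line has mass $p_j$,
proving (1). Given $\ell_j$ and $X_j$, the margin is exponential with rate
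$1-p_j$ if $X_j=1$, and with rate $p_j$ if $X_j=0$. The pair
$(\ell_j,X_j)$ determines $X$, so (2) follows.

For (3), put $b=x_j$. Lemma~\ref{lem:wall} and (1) give, respectively,
\[
 \sum_{y:\,y_j\ne x_j}w(x,y)=p_j(1-p_j)\Pr\{x^b(\ell_j)=x\},\qquad
 \mu(x)=\Pr\{X_j=b\}\Pr\{x^b(\ell_j)=x\}.
\]
Their ratio is $|x_j-p_j|$.
\end{proof}

Up to sign and normalization, the weights $w$ are the off-diagonal entries
of Izmestiev's matrix \cite{Izmestiev}. Identity \eqref{eq:balance} is the
coordinate form of the equilibrium relation
$\sum_yw(x,y)(y-x)=\mu(x)(p-x)$. Its continuous counterpart is the Stein
kernel of a moment map \cite{Fathi}.

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Lemma~\ref{lem:fresh} gives $\E X=p$.

\emph{The dynamics.}
Let $K_j$ be the kernel that moves from $x$ to each $y$ with $y_j\ne x_j$
with probability $q(x,y)$, and otherwise stays at $x$. It is stochastic by
\eqref{eq:balance}, and $\mu$-reversible because $w$ is symmetric.
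From every starting state, \eqref{eq:balance} shows that coordinate $j$
equals one with probability $p_j$ after one step of $K_j$.

Define two $\mu$-reversible Markov generators by
\[
 Gf(x)=\sum_yq(x,y)\bigl(f(y)-f(x)\bigr),\qquad
 G_0f(x)=\sum_y\bigl(k-|D(x,y)|\bigr)q(x,y)\bigl(f(y)-f(x)\bigr).
\]
The rates of $G_0$ are nonnegative because $k\ge\kappa(P)$. An edge
$\{x,y\}$ occurs in exactly $|D(x,y)|$ of the kernels $K_j$, so
\begin{equation}\label{eq:generator}
 G_0+\sum_j(K_j-I)=kG.
\end{equation}
Give each coordinate an independent Poisson clock of rate one, independent
of $X$. Start a process at $Z(0)=X$. Apply $K_j$ whenever clock $j$ rings,
and run $G_0$ between rings. Let $T_j$ be the first ring of clock $j$, and
put
\[
 Y_j=Z_j(T_j-).
\]

\emph{Independence.}
Condition on all ring times. The states at time zero and immediately before
and after each ring in $[0,\max_jT_j]$ form a finite Markov chain started
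from $\mu$. Its steps are kernels $K_i$ and $e^{tG_0}$, all of which are
$\mu$-reversible. Read backward, this sequence is a Markov chain started
from $\mu$ that uses the same kernels in the opposite order.

In the backward chain, $Y_j$ is the $j$th coordinate of a state just
produced by $K_j$. Given all preceding states of that chain, it is
$\operatorname{Bernoulli}(p_j)$. The variables $Y_1,\ldots,Y_n$ are produced
at distinct steps, so their conditional law is the product law. This law
does not depend on the ring times, and it is therefore also their
unconditional law.

\emph{Regression.}
Put $f_j(x)=x_j-p_j$. By \eqref{eq:balance},
\[
 Gf_j=(K_j-I)f_j=-f_j.
\]
Before time $T_j$, the process agrees with the one obtained by deleting
clock $j$. The latter process is independent of $T_j$, and by
\eqref{eq:generator} its generator is $kG-(K_j-I)$. This generator
multiplies $f_j$ by $-(k-1)$. Hence
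\[
 \E[Y_j-p_j\mid X]=f_j(X)\int_0^\infty e^{-t}e^{-(k-1)t}\,dt
 =\frac{X_j-p_j}{k}.
\]
This proves \eqref{eq:regression}. Conditional Jensen gives
\eqref{eq:order}.
\end{proof}

\begin{remark}[Sampling]
Let $P^\circ=\{\theta\in V:\varphi(\theta)\le1\}$ be the polar of $P-p$.
Integration along rays gives
$\mu(x)=\operatorname{vol}(P^\circ\cap N(x))/\operatorname{vol}(P^\circ)$.
To round $p$, it thus suffices to draw a uniform point of $P^\circ$ and
optimize in its direction. Membership in $P^\circ$ takes one linear
optimization over $P$, which is the greedy algorithm for a matroid. The body
lies between balls of radii $n^{-1/2}$ and $\delta^{-1}$, with $\delta$ as
in \eqref{eq:coercive}. Standard convex-body samplers \cite{LovaszVempala}
therefore reach total variation error $\varepsilon$ with a number of oracle
calls polynomial in $n$, $\log(1/\delta)$ and $1/\varepsilon$. The auxiliary
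process $Z$ is used only in the proof.
\end{remark}

\section{The exponential inequality and submodular functions}
\label{sec:exponential}

We perturb the objective by adding a number to each vertex. The logarithm of
the resulting integral is concave in these numbers, and its tangent plane
gives an exponential inequality. Lemma~\ref{lem:regret} separates the
error term into coordinates.

We use Pr\'ekopa's theorem \cite{Prekopa}: if $\Psi(\theta,u)$ is jointly
convex and the integrals are finite, then
$u\mapsto\log\int e^{-\Psi(\theta,u)}\,d\theta$ is concave.

\begin{proof}[Proof of Theorem~\ref{thm:exponential}]
\emph{The tangent inequality.}
For $u:\Omega\to\R$, put
\[
 J(u)=\log\int_V\exp\Bigl(-\max_{y\in\Omega}
                 \bigl[\ip\theta{y-p}-u(y)\bigr]\Bigr)\,d\theta.
\]
The maximum is jointly convex in $(\theta,u)$, so $J$ is concave.
Where the maximizer $X$ is unique, the integrand of $J(tF)$ equals
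$e^{tF(X)-\varphi(\theta)}$ for all sufficiently small $|t|$. For $|t|\le1$,
its difference quotients are bounded by a constant times $e^{-\varphi}$.
The derivative of $J(tF)$ at zero is therefore $\E F(X)$, and concavity
gives $J(F)-J(0)\le\E F(X)$. Equivalently,
\begin{equation}\label{eq:infconv}
 \E\exp\Bigl(\min_{y\in\Omega}
      \bigl[F(y)+h(\theta)-\ip\theta y\bigr]\Bigr)\le\exp\bigl(\E F(X)\bigr).
\end{equation}

\emph{Averaging the margins.}
By \eqref{eq:certificate} and Lemma~\ref{lem:regret}, every $y\in\Omega$
satisfies
\[
 F(y)+h(\theta)-\ip\theta y
 \ge F(X)-\sum_j\Bigl(\alpha_j(X)-\frac{m_j}k\Bigr)_+.
\]
Given $X=x$, the density of $m_j$ is at most $|x_j-p_j|$, by
Lemma~\ref{lem:fresh}. Thus
\[
 \E\Bigl[\Bigl(\alpha_j(x)-\frac{m_j}k\Bigr)_+\Bigm|X=x\Bigr]
 \le|x_j-p_j|\int_0^{k\alpha_j(x)}\Bigl(\alpha_j(x)-\frac sk\Bigr)ds
 =\frac k2|x_j-p_j|\,\alpha_j(x)^2.
\]
Apply Jensen's inequality conditionally on $X$ in \eqref{eq:infconv}.
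This proves the first inequality in \eqref{eq:exponential}. No independence
between the margins is needed.

\emph{Variance and tails.}
For $\lambda\ge0$, the function $\lambda F$ has certificate $\lambda\alpha$,
and $W$ is replaced by $\lambda^2W$. Comparing the terms of order
$\lambda^2$ as $\lambda\downarrow0$ gives $\Var F(X)\le k\,\E W(X)$.
If $F$ is convex and $1$-Lipschitz, then $W\le1$, so
$\E e^{\lambda(F-\E F)}\le e^{k\lambda^2/2}$. Markov's inequality at
$\lambda=t/k$ gives \eqref{eq:upper}.
\end{proof}

\begin{corollary}[Negative dependence on matroid bases]\label{cor:submodular}
Let $X$ have a Wachspress law on a matroid base polytope, and let $Y$ have
independent coordinates with the same means.
\begin{enumerate}
\item If $g$ is nondecreasing and does not depend on coordinate $j$, then
$\Cov(X_j,g(X))\le0$.
\item Every submodular $f:\{0,1\}^n\to\R$ satisfies $\E f(X)\ge\E f(Y)$.
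\item Suppose also that $f$ is nonnegative and nondecreasing, with increments
at most one. Then $m=\E f(X)>0$ and $\eta>0$ imply
\[
 \Pr\{f(X)\ge(1+\eta)m\}\le\exp\Bigl(-\frac{\eta^2m}{4(1+\eta)}\Bigr).
\]
\end{enumerate}
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:fresh}, $x^b(\ell_j)$ has the law of $X$ given $X_j=b$.
The two vertices are adjacent, so $x^1(\ell_j)=x^0(\ell_j)+e_j-e_i$ for
some $i\ne j$. Hence $g(x^1(\ell_j))\le g(x^0(\ell_j))$, proving (1).

The implication from (1) to (2) is due to Qiu--Singla \cite{QiuSingla};
here is the argument. Take $Y$ independent of $X$, and replace
$X_1,\ldots,X_n$ by $Y_1,\ldots,Y_n$ one at a time. Write $\partial_jf$ for
the increment in coordinate $j$. Step $j$ lowers the expectation of $f$ by
\[
 \Cov\bigl(X_j,\partial_jf(Y_1,\ldots,Y_{j-1},X_{j+1},\ldots,X_n)\bigr).
\]
This is nonnegative by (1), since $\partial_jf$ is nonincreasing.

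For (3), identify vertices with sets. For $j\in x$, let $\alpha_j(x)$ be the
increment of $j$ over $\{i\in x:i<j\}$, and put $\alpha_j(x)=0$ otherwise.
Monotonicity and submodularity give
\[
 f(y)\ge f(x\cap y)\ge f(\varnothing)+\sum_{j\in x\cap y}\alpha_j(x)
 =f(x)-\sum_{j\in x\setminus y}\alpha_j(x).
\]
Thus $\alpha$ is a certificate, and $W(x)\le\sum_j\alpha_j(x)\le f(x)$.
Theorem~\ref{thm:exponential} with $k=2$ gives
$\E e^{(\lambda-\lambda^2)f(X)}\le e^{\lambda m}$ for $\lambda\ge0$.
Apply Markov's inequality at $\lambda=\eta/(2+2\eta)$.
\end{proof}

\section{Logistic laws, complete entropy, and the convex distance}
\label{sec:logistic}

Now take $U=\R^n$ and $\theta=a+\xi$. Entropy tensorizes over the
independent coordinates of $\theta$. The difficulty is that resampling many
different coordinates may flip the same coordinate of $X$. For logistic
noise, each resampling crosses an edge with exactly its wall weight, and
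Lemma~\ref{lem:wall} then bounds the total.

\subsection{Marginals and flip rates}

\begin{lemma}[Prescribed marginals]\label{lem:marginals}
Every $p$ in the relative interior of $P$ is the mean of a logistic law.
\end{lemma}
\begin{proof}
We use the standard duality for perturbed optimizers \cite{Berthet}. Put
$\Psi(a)=\E h(a+\xi)-\ip ap$. The function $h$ is Lipschitz and almost
everywhere differentiable, so $\Psi$ is differentiable with
$\nabla\Psi(a)=\E X-p\in V$. Since $\E\xi=0$, Jensen's inequality and
\eqref{eq:coercive} give $\Psi(a)\ge\delta|a|$ on $V$. Thus $\Psi$ attains
its minimum on $V$, and its gradient vanishes there.
\end{proof}

Put $\pi_j=\Pr(X_j=1\mid\ell_j)$. The logistic density is the product of its
distribution function and its tail function. Consequently
\begin{equation}\label{eq:logistic}
 \rho_{\ell_j}(0)=\pi_j(1-\pi_j).
\end{equation}

\begin{lemma}[Bounded rates at every state]\label{lem:rates}
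For every $x\in\Omega$ and every $j$,
\[
 \sum_{y:\,y_j\ne x_j}w(x,y)\le\mu(x).
\]
\end{lemma}
\begin{proof}
Put $b=x_j$. By Lemma~\ref{lem:wall} and \eqref{eq:logistic}, the left side
is $\E[\pi_j(1-\pi_j)\one\{x^b(\ell_j)=x\}]$. Now
$\pi_j(1-\pi_j)\le\Pr(X_j=b\mid\ell_j)$, and
$\E[\Pr(X_j=b\mid\ell_j)\one\{x^b(\ell_j)=x\}]=\mu(x)$ by
\eqref{eq:threshold}.
\end{proof}

Define the rates
\[
 \widetilde q(x,y)=|D(x,y)|\,\frac{w(x,y)}{\mu(x)}.
\]
They are $\mu$-reversible. They are irreducible because the graph of $P$ is
connected. For nonnegative numbers or positive semidefinite matrices
$C_j$, Lemma~\ref{lem:rates} gives
\begin{equation}\label{eq:load}
 \sum_y\widetilde q(x,y)\,|D(x,y)|\sum_{j\in D(x,y)}C_j
 \preceq k^2\sum_jC_j\qquad(x\in\Omega).
\end{equation}

\subsection{Complete entropy production}
For a positive definite random matrix $B$, write
\[
 \mathcal H(B)=\E\Tr(B\log B)-\Tr\bigl[(\E B)\log(\E B)\bigr].
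\]
We use the subadditivity theorem of Chen--Tropp \cite{ChenTropp}. If $B$ is
a bounded function of independent variables $\theta_1,\ldots,\theta_n$, then
$\mathcal H(B)\le\sum_j\E\,\mathcal H_j(B)$, where $\mathcal H_j$ is the
entropy conditional on all variables except $\theta_j$.

\begin{proposition}[Entropy production with constant one]\label{prop:entropy}
For every positive definite matrix function $B$ on $\Omega$, of any size,
\begin{equation}\label{eq:mlsi}
 \mathcal H(B(X))\le\sum_{\{x,y\}}\mu(x)\widetilde q(x,y)\,
 \Tr\bigl[(B(x)-B(y))(\log B(x)-\log B(y))\bigr],
\end{equation}
where the sum is over the edges of $P$.
\end{proposition}
\begin{proof}
Given $\ell_j$, the matrix $B(X)$ takes the value $B_1=B(x^1(\ell_j))$ with
probability $\pi_j$, and the value $B_0=B(x^0(\ell_j))$ otherwise. Write
$\E_j$ for this conditional expectation. Operator concavity gives
$\log\E_jB\succeq\E_j\log B$. Hence
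\begin{align*}
 \mathcal H_j(B)&\le\E_j\Tr(B\log B)-\Tr\bigl[(\E_jB)\,\E_j\log B\bigr]\\
 &=\pi_j(1-\pi_j)\Tr\bigl[(B_1-B_0)(\log B_1-\log B_0)\bigr].
\end{align*}
Take expectations and sum over $j$. By Lemma~\ref{lem:wall} and
\eqref{eq:logistic}, an edge $\{x,y\}$ receives weight $w(x,y)$ from each
$j\in D(x,y)$. Its total weight is $\mu(x)\widetilde q(x,y)$.
\end{proof}

For matrix observables we use the following form of
\cite[Theorem~1.4]{Ercan}. Suppose that a finite irreducible reversible
chain satisfies \eqref{eq:mlsi}, and that a Hermitian function $A$ satisfies
$\frac12\sum_y\widetilde q(x,y)(A(x)-A(y))^2\preceq\Lambda$ at every
state. Then, for every Hermitian $K$ and real $t$,
\begin{equation}\label{eq:ercan}
 \E\Tr e^{K+t(A-\E A)}\le\Tr e^{K+t^2\Lambda}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:logistic}]
The first assertion is Lemma~\ref{lem:marginals}. For (2), combine
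\eqref{eq:differences} and \eqref{eq:load}. They show that
\eqref{eq:ercan} applies with $\Lambda=\frac{k^2}2\sum_jC_j$.

For (1), intersecting $S$ with the face that supports $\mu$ preserves
$\mu(S)$ and can only increase the distance. We may therefore assume that
$S$ lies in that face and $\mu(S)>0$. Put $F(x)=\dist(x,\conv S)$, $Z=F^2$
and $c=4k^2$.

\emph{Self-bounding.}
The function $F$ is convex and $1$-Lipschitz, so it has a certificate with
$|\alpha(x)|\le1$. Cauchy--Schwarz gives
\[
 (Z(x)-Z(y))_+^2\le4Z(x)\,(F(x)-F(y))_+^2
 \le4Z(x)\,|D(x,y)|\sum_{j\in D(x,y)}\alpha_j(x)^2.
\]
By \eqref{eq:load},
\begin{equation}\label{eq:selfbounding}
 \sum_y\widetilde q(x,y)\,(Z(x)-Z(y))_+^2\le c\,Z(x).
\end{equation}
Moreover, $|Z(x)-Z(y)|\le k$ on every edge. Indeed, if
$z\in\conv S\subseteq[0,1]^n$ is nearest to $y$, then
$Z(x)-Z(y)\le|x-z|^2-|y-z|^2\le|D(x,y)|$.

Orient each edge so that $\Delta=Z(x)-Z(y)\ge0$. For the scalar function
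$e^{\lambda Z}$ with $\lambda>0$, its term in \eqref{eq:mlsi} contains the
factor
\[
 e^{\lambda Z(x)}(1-e^{-\lambda\Delta})\lambda\Delta
 \le\lambda^2\Delta^2e^{\lambda Z(x)}.
\]
For $e^{-sZ}$ with $0<s\le1/k$, we have $s\Delta\le1$, and the factor is
\[
 e^{-sZ(x)}(e^{s\Delta}-1)s\Delta\le2s^2\Delta^2e^{-sZ(x)}.
\]
Summing and using \eqref{eq:selfbounding} gives
\begin{equation}\label{eq:herbst}
 \Ent(e^{\lambda Z})\le c\lambda^2\,\E[Ze^{\lambda Z}],\qquad
 \Ent(e^{-sZ})\le2cs^2\,\E[Ze^{-sZ}].
\end{equation}

\emph{The upper Laplace transform.}
Put $\psi(\lambda)=\log\E e^{\lambda Z}$. The first inequality in
\eqref{eq:herbst} reads $(\psi/\lambda)'\le c\psi'$. Integration from zero
gives $\psi(\lambda)/\lambda-\E Z\le c\psi(\lambda)$. At $\lambda=1/(5c)$
this becomes
\begin{equation}\label{eq:upperlaplace}
 \psi\bigl(1/(5c)\bigr)\le\frac{\E Z}{4c}.
\end{equation}

\emph{The mean.}
Put $\chi(s)=-\log\E e^{-sZ}$. The second inequality in \eqref{eq:herbst}
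reads $(\chi/s)'\ge-2c\chi'$. Hence $\E Z\le(1/s+2c)\chi(s)$. Since $Z$
vanishes on $S$, we have $\chi(s)\le\log(1/\mu(S))$. The choice
$s=1/(2c)\le1/k$ gives
\[
 \E Z\le4c\log\frac1{\mu(S)}.
\]
Substitute this in \eqref{eq:upperlaplace}. As $5c=20k^2$, the result is
\eqref{eq:talagrand}.
\end{proof}

\section{Sharpness on a longest edge}\label{sec:sharp}

A point on an edge has only one rounding, so a longest edge tests every
possible construction.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Write $\kappa=\kappa(P)$. All three properties are preserved by replacing a
coordinate $z_j$ with $1-z_j$. We may therefore assume that a longest edge
joins $0$ to $\one_D$, where $|D|=\kappa$. The unique rounding of
$p=\varepsilon\one_D$ equals $\one_D$ with probability $\varepsilon$ and $0$
otherwise.

For (1), suppose $c<\kappa$, and put
$\Phi(z)=(\sum_{j\in D}z_j-c)_+$. For small $\varepsilon$,
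\[
 \E\,\Phi(X-p)=\varepsilon\bigl(\kappa(1-\varepsilon)-c\bigr).
\]
On the other hand, $\Phi(c(Y-p))$ vanishes unless at least two coordinates
of $Y$ equal one, so its expectation is $O(\varepsilon^2)$. The comparison
fails as $\varepsilon\downarrow0$.

For (2), the exponential inequality implies the variance inequality with the
same constant, as in Section~\ref{sec:exponential}. Take $\varepsilon=1/2$
and $F(x)=\sum_{j\in D}x_j$, with certificate
$\alpha_j(x)=x_j\one\{j\in D\}$. Then $\Var F(X)=\kappa^2/4$ and
$\E W(X)=\kappa/4$, which forces $c\ge\kappa$.

For (3), take $\varepsilon=1/2$ and $S=\{0\}$. The inequality becomes
$(1+e^{\kappa/c})/4\le1$, that is, $c\ge\kappa/\log3$.
\end{proof}

\end{document}
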